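\documentclass[12pt,reqno]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Tr}{Tr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\jap}[1]{\langle#1\rangle}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\bbE}{{\mathbb E}}
\newcommand{\bbP}{{\mathbb P}}
\newcommand{\calD}{\mathcal D}
\newcommand{\calE}{\mathcal E}
\newcommand{\sH}{\mathsf H}
\newcommand{\fh}{\mathfrak h}
\newcommand{\1}{\mathbf 1}
\newcommand{\dd}{\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\ee}{\mathrm e}
\newcommand{\eps}{\varepsilon}

\numberwithin{equation}{section}
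\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark*}{Remark}

\begin{document}

\title[A quantum particle among Poisson traps]{The survival probability of a quantum particle among Poisson traps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1989, Edwards and Parris predicted that a quantum particle in a $d$-dimensional medium with random absorbing traps survives until time $t$ with probability of order $\exp(-At^{d/(d+3)})$. We prove upper and lower bounds of this form for the Schr\"odinger equation with Poisson traps in $\bbR^d$, for every $d\geq1$. The main step is a deterministic inequality of Faber--Krahn type: an absorption-free region of volume $V$, whatever its shape, loses mass at a rate at least $cV^{-3/d}$. Its proof applies Serre's compensated integrability to an averaged stress tensor.
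\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Diffusion among random traps}
Let $X$ be a Poisson point process in $\bbR^d$, and let a Brownian particle be killed when it comes within a fixed distance of $X$. By the theorem of Donsker and Varadhan \cite{DV}, the probability of survival until time $t$, averaged over $X$, is
\begin{equation}
\exp\bigl(-(c+o(1))\,t^{d/(d+2)}\bigr),\quad t\to\infty.
\label{eq:DV}
\end{equation}
The exponent has a simple explanation. A ball of radius $R$ is free of traps with probability $\ee^{-cR^d}$, and the particle leaves this ball at a rate proportional to $R^{-2}$. Minimising $R^d+tR^{-2}$ gives \eqref{eq:DV}. No other region does better, because the ball minimises the lowest Dirichlet eigenvalue at fixed volume (the Faber--Krahn inequality). We refer to \cite{Sz} for a full account.

\subsection{The Edwards--Parris prediction}
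For a quantum particle, traps are described by an imaginary potential. The wave function solves
\[
\ii\partial_tu=Hu,\quad u(0)=\phi,\qquad H=-\Delta-\ii W,
\]
where $W\geq0$ is supported near $X$. The \emph{averaged survival probability} is
\begin{equation}
\Pi(t)=\bbE\,\norm{\ee^{-\ii tH}\phi}^2 .
\label{eq:Pi}
\end{equation}
An absorbing wall reflects long waves almost completely. As a result, the lowest mode of a trap-free ball of radius $R$ decays at a rate proportional to $R^{-3}$. Minimising $R^d+tR^{-3}$ suggests that
\begin{equation}
\Pi(t)\approx\exp\bigl(-At^{d/(d+3)}\bigr).
\label{eq:EP}
\end{equation}
This law was predicted by Parris \cite{P1} for $d=1$ and by Edwards and Parris \cite{EP} for general $d$; see also \cite{P2}. Krapivsky, Luck and Mallick \cite{KLM} later rederived it and proposed values for $A$. These papers are mostly phrased in terms of tight-binding models, treated in the long-wavelength approximation. They compute the contribution of long waves in large compact voids and take it to be the dominant one. We are not aware of a published proof of \eqref{eq:EP} in any dimension.

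\subsection{The quantum case: overview}
The difficulty lies in the upper bound for $\Pi(t)$. The group $\ee^{-\ii tH}$ does not preserve positivity, its decay rate is not monotone in $W$, and there is no min-max principle for this rate. One has to exclude long-lived states at all energies and in regions of all shapes, including regions that contain traps near the zeros of the wave function.

\medskip
\emph{Our purpose is to prove \eqref{eq:EP} for the Schr\"odinger equation in $\bbR^d$, in every dimension, up to the value of the constant $A$.}
\medskip

This is Theorem~\ref{thm:main}. Our second result, Theorem~\ref{thm:FK}, is the corresponding substitute for the Faber--Krahn inequality. Both follow from a lower bound for $\norm{(H-E)u}$ with real $E$, stated as Theorem~\ref{thm:quasi}.

There are two standard ways of proving such lower bounds. The first deduces them from observability estimates for $-\Delta$, as in \cite{AL}. This squares the observability constant, and for a ball it produces $R^{-4}$ instead of $R^{-3}$. The second is the Rellich--Morawetz identity with the multiplier $x\cdot\nabla$. It gives the right answer for a ball, but it involves the diameter of the region, whereas the probability of a void is governed by its volume.

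We use the local law behind the second method: the divergence of the stress tensor of $u$ is the force exerted by the traps. Serre's inequality \cite{Se} bounds the determinant of a positive semi-definite tensor by its divergence, and so it is sensitive to volume. As noted in \cite{Se}, the tensor associated with the Schr\"odinger equation is not positive. We restore positivity by averaging over a scale $r$. This creates an error of size $r^{-3}$, which is just small enough when $r$ is a large multiple of $V^{1/d}$.

\subsection{The structure of the paper}
Section~\ref{sec:frame} describes the model, and Section~\ref{sec:results} contains the statements. The stress tensor is studied in Section~\ref{sec:stress} and applied in Section~\ref{sec:quasi}. The upper and lower bounds for $\Pi(t)$ are proved in Sections~\ref{sec:upper} and~\ref{sec:lower}. Four inequalities quoted from the literature are stated in Appendix~\ref{sec:app}.

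\subsection{Notation}
We write $\norm{\cdot}_q$ for the norm of $L^q(\bbR^d)$ and omit the index when $q=2$. The Sobolev spaces are $\sH^1$ and $\sH^2$, the Lebesgue measure of $\Omega$ is $\abs{\Omega}$, and $B(x,r)$ is an open ball. For $V>0$ we set
\[
[v]_V=\sup_{\abs{\Omega}\leq V}\int_\Omega\abs{v}^2 .
\]
We fix a real radial function $\eta\in C_c^\infty(B(0,1))$ with $\norm{\eta}=1$ and put $\eta_r(x)=r^{-d/2}\eta(x/r)$. The letters $c$, $C$ denote positive constants that may change from line to line.

\section{The dissipative framework}\label{sec:frame}

\subsection{Absorbing potentials}
Throughout, we fix parameters $a>0$, $b\geq a+1$ and $\Gamma\geq1$.

\begin{definition}\label{def:adm}
Let $X\subset\bbR^d$ be closed. A measurable function $W$ is \emph{admissible for $X$} if
\begin{equation}
\Gamma^{-1}\1_{\{\dist(x,X)\leq a\}}\leq W(x)\leq\Gamma\,\1_{\{\dist(x,X)\leq b\}}
\label{eq:W1}
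\end{equation}
and, in the case $d\geq4$ only,
\begin{equation}
\abs{W(x)^{1/(3d)}-W(y)^{1/(3d)}}\leq\Gamma\abs{x-y}.
\label{eq:W2}
\end{equation}
\end{definition}

For $d\leq3$ and suitable parameters, this includes a constant absorption rate on a union of balls centred at $X$. In every dimension it includes $W(x)=g(\dist(x,X))$ with $g(s)=(1-s^2)_+^{3d}$, or with the usual bump function $g(s)=\ee^{-1/(1-s^2)}\1_{\{s<1\}}$. Conditions similar to \eqref{eq:W2} are familiar from the theory of damped waves \cite{BH,AL}.

We will need to fill the exterior of a large ball with traps. For $N>2b$, put
\begin{equation}
W_N(x)=\max\bigl\{W(x),\ \min\{1,(\abs{x}-N+a+1)_+\}^{3d}\bigr\}.
\label{eq:WN}
\end{equation}
If $W$ is admissible for $X$, then $W_N$ is admissible for $X\cup\{\abs{x}\geq N\}$. Moreover, $0\leq W_N-W\leq1$, we have $W_N=W$ for $\abs{x}\leq N-b$, and $W_N\geq1$ for $\abs{x}\geq N$.

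\subsection{The operator $H$}
We consider $H=-\Delta-\ii W$ and $H_N=-\Delta-\ii W_N$ on the domain $\sH^2$. The operators $\ii H$ and $\ii H_N$ are m-accretive, so the evolution is contractive for $t\geq0$. We will use Wei's form of the Gearhart--Pr\"uss theorem.

\begin{proposition}[{\cite[Theorem~1.3]{Wei}}]\label{prp:Wei}
Let $\ii H$ be m-accretive. If $\norm{(H-E)u}\geq\gamma\norm{u}$ for all $E\in\bbR$ and all $u$ in the domain of $H$, then $\norm{\ee^{-\ii tH}}\leq\ee^{\pi/2-\gamma t}$ for $t\geq0$.
\end{proposition}

\section{Main results}\label{sec:results}

\subsection{The survival probability}

\begin{theorem}\label{thm:main}
Let $d\geq1$ and let $X$ be a Poisson process in $\bbR^d$ of constant intensity $\nu>0$. Let $W$ be a jointly measurable random function which is almost surely admissible for $X$. Let $\phi$ be a Schwartz function with $\norm{\phi}=1$ and $\int\phi\neq0$. Then there are $c,C>0$ such that the survival probability \eqref{eq:Pi} satisfies
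\[
\exp\bigl(-Ct^{d/(d+3)}\bigr)\leq\Pi(t)\leq\exp\bigl(-ct^{d/(d+3)}\bigr)
\]
for all sufficiently large $t$.
\end{theorem}

\begin{remark*}\leavevmode
\begin{enumerate}[1.]
\item The intensity, the size and the strength of the traps are arbitrary. The condition $\int\phi\neq0$ is used only for the lower bound.
\item By \eqref{eq:W1}, the absorption rate stays bounded where many traps overlap. We do not consider unbounded sums of single-trap potentials.
\item We do not prove that $t^{-d/(d+3)}\log\Pi(t)$ has a limit. The proof relies on the local conservation of momentum in $\bbR^d$, and we make no claim about lattice models.
\end{enumerate}
\end{remark*}

\subsection{A Faber--Krahn inequality for the decay rate}

\begin{theorem}\label{thm:FK}
Let $W$ be admissible for a closed set $X$, and suppose that $\{x:\dist(x,X)>a\}$ has measure at most $V$, where $V\geq1$. Then
\[
\norm{\ee^{-\ii tH}}\leq\ee^{\pi/2}\exp\bigl(-ctV^{-3/d}\bigr),\quad t\geq0,
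\]
where $c>0$ depends only on $d,a,b,\Gamma$. The power $V^{-3/d}$ is optimal as $V\to\infty$.
\end{theorem}

\subsection{A lower bound for $H-E$}
The next statement says that an approximate eigenfunction with error $r^{-3}$ cannot exist if the traps force it to concentrate on a volume much smaller than $r^d$.

\begin{theorem}\label{thm:quasi}
For every $\kappa\in(0,1]$ there are $\eps\in(0,1]$ and $r_0\geq1$, depending only on $\kappa,d,a,b,\Gamma$, with the following property. Let $W$ be admissible, $r\geq r_0$, $E\in\bbR$ and $u\in\sH^2$. Suppose that
\begin{equation}
\kappa\norm{v}^2\leq\int W\abs{v}^2+r^2\norm{(\Delta+E)v}^2+[v]_{\eps r^d}
\label{eq:conc}
\end{equation}
for all $v\in\sH^2$ supported within distance $1$ of $\supp u$. Then
\[
\norm{(H-E)u}\geq r^{-3}\norm{u}.
\]
\end{theorem}

\section{The averaged stress tensor}\label{sec:stress}

This section concerns the free Laplacian only. Constants here depend only on $d$ and $\kappa$.

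\subsection{An affine uncertainty principle}

\begin{lemma}\label{lma:affine}
Let $0\neq v\in\sH^1$ satisfy $\int_\Omega\abs{v}^2\geq\kappa\norm{v}^2$, where $\kappa>0$ and $\abs{\Omega}<\infty$. Then the matrix $M=\Re\int\nabla v\otimes\overline{\nabla v}$ satisfies $\det M\geq c\abs{\Omega}^{-2}\norm{v}^{2d}$.
\end{lemma}

\begin{proof}
We use Nash's Fourier splitting argument with an ellipsoid in place of a ball. Let $\norm{v}=1$. The matrix $M=\int\xi\otimes\xi\,\abs{\widehat v(\xi)}^2\dd\xi$ is positive definite. Put $Z=\{\xi:\jap{M^{-1}\xi,\xi}\leq4d/\kappa\}$. By Chebyshev's inequality, $\norm{\widehat v\,\1_{Z^c}}\leq\sqrt\kappa/2$. The inverse Fourier transform of $\widehat v\,\1_Z$ is bounded by $\abs{Z}^{1/2}$. Hence
\[
\sqrt\kappa\leq(\abs{\Omega}\abs{Z})^{1/2}+\sqrt\kappa/2 .
\]
It remains to note that $\abs{Z}=C(\det M)^{1/2}$.
\end{proof}

\subsection{The force needed to confine a wave}

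\begin{proposition}\label{prp:force}
Let $u\in\sH^2$, $\norm{u}=1$, $E\in\bbR$ and $G=(-\Delta-E)u$. Suppose that $\int_\Omega\abs{u}^2\geq\kappa>0$ for a set $\Omega$ with $\abs{\Omega}\leq\eps r^d$, where $\eps,r>0$. In any orthonormal coordinates, put
\[
D_j=\norm{G\,\partial_ju}_1+r^{-1}\norm{Gu}_1+r^{-3},\qquad\calD=(D_1\cdots D_d)^{1/d}.
\]
\begin{enumerate}[\rm(i)]
\item We have $\calD\geq c\,\eps^{-2/d}r^{-3}$.
\item If $E>0$ and $\norm{Gu}_1\leq\kappa E/8$, then $\calD\geq c\,\eps^{-1/d}(Er^2)^{1/(2d)}r^{-3}$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $x\in\bbR^d$ let $v_x(y)=\eta_r(x-y)u(y)$, and define
\[
\rho(x)=\norm{v_x}^2,\qquad T(x)=\Re\int\nabla v_x\otimes\overline{\nabla v_x}\,\dd y .
\]
Then $\int\rho=1$, and $T(x)$ is a real positive semi-definite symmetric matrix.

\emph{Step 1: an upper bound for $\det T$.}
Put $S_{jl}=\Re(\partial_ju\,\partial_l\overline u)$. Expanding the product and integrating by parts, we find
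\begin{equation}
T_{jl}=\eta_r^2*S_{jl}+\bigl(\partial_j\eta_r\,\partial_l\eta_r-\tfrac12\partial_j\partial_l(\eta_r^2)\bigr)*\abs{u}^2 .
\label{eq:T}
\end{equation}
Since $\Delta u=-Eu-G$, we have, in the sense of distributions,
\begin{equation}
\abs{\nabla u}^2=\tfrac12\Delta\abs{u}^2+E\abs{u}^2+\Re(G\overline u).
\label{eq:grad}
\end{equation}
Consequently,
\begin{align*}
\sum_l\partial_lS_{jl}
&=\tfrac12\partial_j\abs{\nabla u}^2+\Re(\Delta u\,\partial_j\overline u)\\
&=\tfrac14\partial_j\Delta\abs{u}^2+\tfrac12\partial_j\Re(G\overline u)-\Re(G\,\partial_j\overline u);
\end{align*}
the terms containing $E$ have cancelled. We insert this into \eqref{eq:T} and move the outer derivatives onto the kernels, each derivative contributing a factor $r^{-1}$. This gives $\norm{(\Div T)_j}_1\leq CD_j$. The tensor $T$ is smooth and integrable, so Proposition~\ref{prp:Serre} yields
\begin{equation}
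\norm{(\det T)^{1/d}}_{d/(d-1)}\leq C\calD .
\label{eq:detup}
\end{equation}

\emph{Step 2: proof of} (i).
Let $\mu(x)=\abs{\Omega\cap B(x,r)}$. Then $\mu\leq\eps r^d$ and $\int\mu\leq C\eps r^{2d}$. Let
\[
Y=\Bigl\{x:\ \rho(x)>0,\ \int_\Omega\abs{v_x}^2\geq\tfrac\kappa2\rho(x)\Bigr\}.
\]
The integral of $\int_\Omega\abs{v_x}^2$ over $x$ is at least $\kappa$, and the complement of $Y$ contributes at most $\kappa/2$ to it. Thus $\int_Y\rho\geq\kappa/2$. Since $v_x$ is supported in $B(x,r)$, Lemma~\ref{lma:affine} gives
\begin{equation}
\det T\geq c\rho^d\mu^{-2}\quad\text{on }Y.
\label{eq:det1}
\end{equation}
By H\"older's inequality and \eqref{eq:detup},
\[
\frac\kappa2\leq C\int(\det T)^{1/d}\mu^{2/d}\leq C\calD\Bigl(\int\mu^2\Bigr)^{1/d}\leq C\calD\,\eps^{2/d}r^3 .
\]

\emph{Step 3: proof of} (ii).
By \eqref{eq:T} and \eqref{eq:grad}, $\Tr T\geq E\rho-\eta_r^2*\abs{Gu}$. Let $Y'$ be the part of $Y$ where $\eta_r^2*\abs{Gu}\leq E\rho/2$. Then
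\[
\int_{Y'}\rho\geq\frac\kappa2-\frac{2\norm{Gu}_1}{E}\geq\frac\kappa4 .
\]
On $Y'$, the largest eigenvalue of $T$ is at least $E\rho/(2d)$. Every eigenvalue is at least $cr^{-2}\rho$, by the one-dimensional Poincar\'e inequality for $v_x$. Hence $\det T\geq c\rho^dEr^{2-2d}$ on $Y'$. The geometric mean of this bound and \eqref{eq:det1} is
\[
\det T\geq c\rho^d\mu^{-1}(Er^2)^{1/2}r^{-d}\quad\text{on }Y'.
\]
Arguing as in Step 2, we obtain
\[
\frac\kappa4\leq C\calD\,(Er^2)^{-1/(2d)}\,r\Bigl(\int\mu\Bigr)^{1/d}\leq C\calD\,(Er^2)^{-1/(2d)}\eps^{1/d}r^3 .\qedhere
\]
\end{proof}

\section{Approximate eigenfunctions}\label{sec:quasi}

Here we prove Theorem~\ref{thm:quasi} and the inequality of Theorem~\ref{thm:FK}. Constants depend only on $\kappa,d,a,b,\Gamma$; in particular, they do not depend on $\eps$. The scale $r$ is assumed to be large.

\subsection{Preliminaries}
Under the hypotheses of Theorem~\ref{thm:quasi}, suppose for a contradiction that $\norm{u}=1$ and that $f=(H-E)u$ satisfies $\norm{f}<r^{-3}$. The imaginary and real parts of $\jap{f,u}$ give
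\begin{equation}
\int W\abs{u}^2\leq r^{-3},\qquad0\leq\norm{\nabla u}^2\leq E+r^{-3}.
\label{eq:basic1}
\end{equation}
Therefore $G=(-\Delta-E)u=f+\ii Wu$ satisfies
\begin{equation}
\norm{G}\leq Cr^{-3/2},\qquad\norm{Gu}_1\leq2r^{-3}.
\label{eq:basic2}
\end{equation}
For $v=u$, the first two terms on the right of \eqref{eq:conc} are $O(r^{-1})$. So there is a set $\Omega$ with
\begin{equation}
\abs{\Omega}\leq\eps r^d,\qquad\int_\Omega\abs{u}^2\geq\kappa/2,
\label{eq:Omega}
\end{equation}
and Proposition~\ref{prp:force} applies with $\kappa/2$ in place of $\kappa$. If $E\leq1$, then \eqref{eq:basic1}, \eqref{eq:basic2} and the Cauchy--Schwarz inequality give
\begin{equation}
\calD\leq Cr^{-3}+r^{-3/2}\norm{W^{1/2}\nabla u}.
\label{eq:Dlow}
\end{equation}
To estimate the last term, take a maximal $1$-separated subset $\{y_j\}$ of $X$ and put $B_j=B(y_j,b+1)$, $B_j'=B(y_j,a)$. The balls $B_j$ have bounded overlap and cover $\{W\neq0\}$, while $W\geq\Gamma^{-1}$ on $B_j'$.

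We now derive a contradiction in each of four cases.

\subsection{The case $E\leq r^{-3/2}$}
Here $\norm{\nabla^2u}=\norm{\Delta u}\leq Cr^{-3/2}$. The Poincar\'e inequality modulo affine functions gives
\[
\norm{\nabla u}_{L^2(B_j)}\leq C\norm{u}_{L^2(B_j')}+C\norm{\nabla^2u}_{L^2(B_j)} .
\]
Squaring and summing over $j$, we get $\norm{W^{1/2}\nabla u}\leq Cr^{-3/2}$. Thus $\calD\leq Cr^{-3}$ by \eqref{eq:Dlow}. For small $\eps$ this contradicts Proposition~\ref{prp:force}(i).

\subsection{The case $r^{-3/2}<E\leq1$}
We use polynomial approximation, as in proofs of the Logvinenko--Sereda theorem (cf.\ \cite{Ko}). Define $u_1$ by $\widehat u_1=\widehat u\,\1_{\{\abs{\xi}\leq2\}}$. Then
\[
\norm{u-u_1}_{\sH^1}\leq C\norm{G}\leq Cr^{-3/2},\qquad\norm{\partial^\alpha u_1}\leq2^{\abs{\alpha}} .
\]
Let $p_j$ be the Taylor polynomial of $u_1$ at $y_j$ of degree $n\geq1$. Taylor's formula and the Sobolev embedding on each $B_j$ give
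\[
\sum_j\norm{u_1-p_j}_{\sH^1(B_j)}^2\leq(C^n/n!)^2 .
\]
We also have $\norm{p_j}_{\sH^1(B_j)}\leq C^n\norm{p_j}_{L^2(B_j')}$. This holds for any polynomial of degree at most $n$, as one sees by expanding it in Legendre polynomials on a cube inscribed in $B_j'$. Together with \eqref{eq:basic1}, these bounds yield
\[
\norm{W^{1/2}\nabla u}\leq C^n\bigl(r^{-3/2}+1/n!\bigr).
\]
Take the least $n$ with $n!\geq r^{3/2}$. Then $n=o(\log r)$, and \eqref{eq:Dlow} gives $\calD\leq r^{-3+o(1)}$. On the other hand, Proposition~\ref{prp:force}(ii) applies by \eqref{eq:basic2} and gives $\calD\geq cr^{-3+1/(4d)}$. This is impossible for large $r$.

\subsection{The case $E>1$, $d\leq3$}
Put $\tau=r^{3/2}$ and $A=(1+\tau^2(\Delta+E)^2)^{1/2}$, so that
\[
A^{-2}=\tau^{-1}\Im(-\Delta-E-\ii/\tau)^{-1}.
\]
Proposition~\ref{prp:KRS} and H\"older's inequality give
\[
\norm{\1_\Omega A^{-1}}^2=\norm{\1_\Omega A^{-2}\1_\Omega}\leq C\tau^{-1}\abs{\Omega}^{2/(d+1)}\leq C\eps^{2/(d+1)},
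\]
because $2d/(d+1)\leq3/2$. By \eqref{eq:basic2}, $\norm{Au}\leq C$. Hence $\int_\Omega\abs{u}^2\leq C\eps^{2/(d+1)}$, which contradicts \eqref{eq:Omega} for small $\eps$.

\subsection{The case $E>1$, $d\geq4$}
At high energy, the traps exert a large force in the direction of motion. We therefore pass to a part of $u$ that moves in a single direction, so that only one of the factors $D_j$ is large.

Put $\sigma=r^{1/d}$, $\varphi=\eta_{1/\sigma}$ and $w=W+r^{-3}$. Since $\sigma^{-3d}=r^{-3}$, condition \eqref{eq:W2} implies
\begin{equation}
w(y)\leq Cw(x)\quad\text{for }\abs{x-y}\leq1/\sigma .
\label{eq:slow}
\end{equation}
By \eqref{eq:basic1} and the formula $G=f+\ii Wu$,
\begin{equation}
\int\bigl(w\abs{u}^2+w^{-1}\abs{G}^2\bigr)\leq6r^{-3}.
\label{eq:weighted}
\end{equation}
For $g\in L^2$ and $\xi\in\bbR^d$, consider the windowed Fourier transform
\[
g_\xi(x)=(2\pi)^{-d/2}\int\ee^{\ii\xi\cdot(x-y)}\varphi(x-y)g(y)\,\dd y .
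\]
Plancherel's theorem in $\xi$ gives, for every $x$,
\[
\int\abs{g_\xi}^2\dd\xi=\varphi^2*\abs{g}^2,\qquad
\int\abs{(\nabla-\ii\xi)g_\xi}^2\dd\xi=\abs{\nabla\varphi}^2*\abs{g}^2 .
\]
In particular, $\int\norm{u_\xi}^2\dd\xi=1$. By \eqref{eq:slow} and \eqref{eq:weighted},
\[
\iint\bigl(w\abs{u_\xi}^2+\sigma^{-2}w\abs{(\nabla-\ii\xi)u_\xi}^2+w^{-1}\abs{G_\xi}^2\bigr)\dd x\,\dd\xi\leq Cr^{-3}.
\]
Moreover, $(-\Delta-E)u_\xi=G_\xi$. Hence there is $\xi$ with $u_\xi\neq0$ such that $v=u_\xi/\norm{u_\xi}$ and $F=(-\Delta-E)v$ satisfy
\begin{equation}
\int\bigl(w\abs{v}^2+\sigma^{-2}w\abs{(\nabla-\ii\xi)v}^2+w^{-1}\abs{F}^2\bigr)\leq Cr^{-3}.
\label{eq:piece}
\end{equation}

Since $r^{-3}\leq w\leq\Gamma+1$, we obtain $\norm{F}\leq Cr^{-3/2}$ and $\norm{(\nabla-\ii\xi)v}\leq C\sigma$. Also $\norm{\nabla v}^2\leq E+\norm{F}\leq2E$, and therefore $\abs{\xi}\leq C\sigma\sqrt E$. The Cauchy--Schwarz inequality and \eqref{eq:piece} give
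\[
\norm{Fv}_1\leq Cr^{-3},\qquad\norm{F\,(\nabla-\ii\xi)v}_1\leq C\sigma r^{-3}.
\]
Choose the first coordinate axis so that it contains $\xi$. The quantities of Proposition~\ref{prp:force}, computed for $v$, then satisfy $D_1\leq C\sigma\sqrt E\,r^{-3}$ and $D_j\leq C\sigma r^{-3}$ for $j\geq2$. Thus
\[
\calD\leq C\sigma E^{1/(2d)}r^{-3}=C(Er^2)^{1/(2d)}r^{-3}.
\]
The function $v$ is supported within distance $1$ of $\supp u$. So \eqref{eq:conc} and \eqref{eq:piece} show that $v$ satisfies \eqref{eq:Omega} with some set $\Omega$. For small $\eps$, the last bound contradicts Proposition~\ref{prp:force}(ii). This proves Theorem~\ref{thm:quasi}.\qed

\subsection{Proof of the inequality in Theorem~\ref{thm:FK}}
Take $\kappa=1/\Gamma$ and $r=\max\{r_0,(V/\eps)^{1/d}\}$. Since $W\geq\kappa$ outside a set of measure at most $\eps r^d$, condition \eqref{eq:conc} holds for all $v$ and $E$. Now apply Theorem~\ref{thm:quasi} and Proposition~\ref{prp:Wei}. Optimality is proved in Section~\ref{sec:opt}.\qed

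\section{The upper bound for the survival probability}\label{sec:upper}

We now check \eqref{eq:conc} for Poisson traps, outside an event of probability $\ee^{-cr^d}$. From here on, constants may also depend on $\nu$ and $\phi$.

\subsection{Cells and spectral windows}
Let $h=\min\{1,a\}/\sqrt d$. By a \emph{cell} we mean a cube $Q$ of the grid $h\bbZ^d$. Set $\omega_Q=1$ if $Q$ meets $X$ and $\omega_Q=0$ otherwise. These variables are independent, with mean $p=1-\ee^{-\nu h^d}$, and
\[
W_0:=\sum_Q\omega_Q\1_Q\leq\Gamma W\quad\text{a.e.}
\]
We fix $\kappa=p/(10\Gamma)$ and take $\eps$ from Theorem~\ref{thm:quasi}. For large $r$, put
\[
V=\eps r^d,\qquad E_*=r^{2d+6}.
\]

Let $E_0\in r^{-1}\bbZ$, $E_0\geq-1$, and let $L=L(E_0)$ be the least multiple of $2h$ with $L\geq\max\{E_0,E_*\}$. Consider the overlapping cubes
\[
\Lambda_j=\tfrac L2\bigl(j+[-1,1]^d\bigr),\quad j\in\bbZ^d .
\]
Each of them is a union of cells. We regard $\Lambda_j$ as a torus and denote by $P$ the spectral projection of $-\Delta$ on this torus for the interval $[E_0-2/r,E_0+2/r]$.

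\begin{lemma}\label{lma:beta}
Let $\beta=\max_{Q\subset\Lambda_j}\norm{\1_QP}^2$. Then $\beta\leq Cr^{-1/2}$. If $E_0>E_*$, then $\beta\leq CE_0^{-1/2}$.
\end{lemma}

\begin{proof}
Suppose that the Fourier support of $v$, a subset of $\frac{2\pi}L\bbZ^d$, has at most $K$ points on each line parallel to the $i$th axis. By the Cauchy--Schwarz inequality and Parseval's identity, the integral of $\abs{v}^2$ over any slice $x_i=\mathrm{const}$ is at most $(K/L)\norm{v}^2$. Hence $\norm{\1_Qv}^2\leq(K/L)\norm{v}^2$.

For any real $E'$, the condition $\abs{\xi_i^2-E'}\leq2/r$ confines $\xi_i$ to two intervals of length $Cr^{-1/2}$. So for $v\in\Ran P$ we can take $K\leq C(1+Lr^{-1/2})$, which proves the first bound.

If $E_0>E_*$, split $v$ into $d$ parts according to which $\abs{\xi_i}$ is the largest. On the $i$th part $\abs{\xi_i}\geq c\sqrt{E_0}$, and the two intervals have length at most $CE_0^{-1/2}$. This proves the second bound.
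\end{proof}

\subsection{A large deviation estimate}
Call the pair $(E_0,j)$ \emph{good} if
\begin{equation}
\frac p2\norm{v}^2\leq\int_{\Lambda_j}W_0\abs{v}^2+[v]_V\quad\text{for all }v\in\Ran P .
\label{eq:good}
\end{equation}

\begin{lemma}\label{lma:good}
For large $r$, the probability that $(E_0,j)$ is not good is at most $2\ee^{-p^2V/64}$ if $E_0\leq E_*$, and at most $\ee^{-c\sqrt{E_0}}$ if $E_0>E_*$.
\end{lemma}

\begin{proof}
We may assume that $P\neq0$. Let $\Phi(\omega)$ be the largest eigenvalue of
\[
\sum_{Q\subset\Lambda_j}(p-\omega_Q)P\1_QP\quad\text{on }\Ran P .
\]
The summands are independent and centred, their norms are at most $\beta$, and the sum of their squares is at most $\beta P$. By Proposition~\ref{prp:Bern},
\begin{equation}
\bbP(\Phi>p/4)\leq(\rank P)\,\ee^{-c/\beta}\leq CL^{2d}\ee^{-c/\beta}.
\label{eq:bern}
\end{equation}
The inequality $\Phi\leq p/4$ implies \eqref{eq:good}. In view of Lemma~\ref{lma:beta}, this settles the case $E_0>E_*$.

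Let $E_0\leq E_*$. By \eqref{eq:bern}, the event $\mathcal A=\{\Phi\leq p/4\}$ has probability at least $1/2$. By Proposition~\ref{prp:Tal}, the convex distance from $\omega$ to $\mathcal A$ is less than $p\sqrt V/4$ with probability at least $1-2\ee^{-p^2V/64}$. We check \eqref{eq:good} for every such $\omega$.

Let $v\in\Ran P$, $\norm{v}=1$, and put $\alpha_Q=\int_Q\abs{v}^2$. Let $\Omega$ be the union of the cells with $\alpha_Q>1/V$. There are at most $V$ of them, so $\abs{\Omega}\leq V$. The remaining cells satisfy $\sum\alpha_Q^2\leq1/V$. By the definition of the convex distance, there is $\omega'\in\mathcal A$ such that the sum of $\alpha_Q$ over the remaining cells with $\omega_Q\neq\omega_Q'$ is at most $p/4$. Therefore
\[
p-\int W_0\abs{v}^2=\sum_Q(p-\omega_Q)\alpha_Q\leq\Phi(\omega')+\frac p4+\int_\Omega\abs{v}^2\leq\frac p2+[v]_V .\qedhere
\]
\end{proof}

\subsection{Decay in an exponentially large ball}

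\begin{proposition}\label{prp:gap}
There is $c_0>0$ such that for all large $r$ and $N=\ee^{c_0r^d}$, the following holds with probability at least $1-\ee^{-c_0r^d}$:
\[
\norm{(H_N-E)u}\geq\tfrac12r^{-3}\norm{u}\quad\text{for all }E\in\bbR,\ u\in\sH^2 .
\]
\end{proposition}

\begin{proof}
For each $E_0$, at most $CN^d$ cubes $\Lambda_j$ meet $B(0,N)$. By Lemma~\ref{lma:good}, the probability that one of these pairs $(E_0,j)$ is not good is at most
\[
CN^d\Bigl(rE_*\ee^{-p^2V/64}+\sum_{E_0>E_*}\ee^{-c\sqrt{E_0}}\Bigr)\leq N^d\ee^{-cr^d}.
\]
This is at most $\ee^{-c_0r^d}$ if $c_0$ is small. Assume from now on that all these pairs are good.

Let $\norm{u}=1$ and $f=(H_N-E)u$. We may assume that $\norm{f}\leq1$, so that $E\geq-1$ and $\norm{\nabla u}^2\leq E+1$. Choose $E_0\in r^{-1}\bbZ$ with $E\leq E_0\leq E+1/r$.

We claim that \eqref{eq:conc} holds, with $W_N$ in place of $W$, for every $v\in\sH^2$ supported in the interior of some $\Lambda_j$. If $\Lambda_j$ does not meet $B(0,N)$, this is clear, since $W_N\geq1$ there. Otherwise, regard $v$ as a function on the torus. Then $\norm{v-Pv}\leq r\norm{(\Delta+E)v}$, and \eqref{eq:good} applied to $Pv$ gives
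\[
\frac p2\norm{v}^2\leq2\int W_0\abs{v}^2+2[v]_V+5\norm{v-Pv}^2 .
\]
Since $W_0\leq\Gamma W_N$ and $\kappa=p/(10\Gamma)$, the claim follows.

Take a real $\zeta\in C_c^\infty((-\frac13,\frac13)^d)$ such that the functions $\zeta_j(x)=\zeta(x/L-j/2)$ satisfy $\sum_j\zeta_j^2=1$. By the claim, Theorem~\ref{thm:quasi} applies to each $\zeta_ju$:
\[
r^{-3}\norm{\zeta_ju}\leq\norm{\zeta_jf}+\norm{2\nabla\zeta_j\cdot\nabla u+u\Delta\zeta_j}.
\]
Taking $\ell^2$ norms in $j$, we obtain
\[
r^{-3}\leq\norm{f}+CL^{-1}(\norm{\nabla u}+1)\leq\norm{f}+CL^{-1/2}\leq\norm{f}+Cr^{-d-3}.\qedhere
\]
\end{proof}

\subsection{Proof of the upper bound in Theorem~\ref{thm:main}}
Let $u(t)=\ee^{-\ii tH}\phi$. Since $\norm{Hu(t)}\leq\norm{H\phi}\leq C$, we have $\norm{\nabla u(t)}^2=\Re\jap{Hu(t),u(t)}\leq C$. For $\theta(x)=\min\{\abs{x},N\}$,
\[
\frac{\dd}{\dd t}\norm{\theta u}^2\leq4\norm{\theta u}\norm{\nabla u},
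\]
and so $\norm{\theta u(t)}\leq C(1+t)$. The function $W_N-W$ vanishes for $\abs{x}\leq N/2$. Duhamel's formula therefore gives
\[
\norm{u(t)-\ee^{-\ii tH_N}\phi}\leq\int_0^t\norm{(W_N-W)u(s)}\dd s\leq C(1+t)^2/N .
\]
On the event of Proposition~\ref{prp:gap} we apply Proposition~\ref{prp:Wei} to $H_N$. On its complement we use $\norm{u(t)}\leq1$. The result is
\[
\Pi(t)\leq\ee^{-c_0r^d}+C\ee^{-t/r^3}+C(1+t)^4\ee^{-2c_0r^d}.
\]
It remains to take $r=t^{1/(d+3)}$.\qed

\section{Long-lived modes and the lower bound}\label{sec:lower}

An approximate eigenfunction with error $R^{-3}$ controls the evolution only up to times of order $R^3$, whereas we need $t=R^{d+3}$. We therefore construct an exact eigenfunction.

\subsection{The lowest mode of a spherical void}
Let $\lambda_1$ and $\psi_1>0$ be the lowest Dirichlet eigenvalue of the unit ball and its normalised eigenfunction, extended by zero. Put $B=B(0,R)$, $\psi_R(x)=R^{-d/2}\psi_1(x/R)$ and
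\[
\calE(v)=\norm{\nabla v}^2+\int W\abs{v}^2 .
\]

\begin{lemma}\label{lma:mode}
Let $W\geq0$ be bounded and vanish on $B$. Suppose that
\begin{equation}
\int_{\partial B}\abs{v}^2+R^{-1}\int_{B^c}\abs{v}^2\leq K\calE(v),\quad v\in\sH^1 .
\label{eq:coerc}
\end{equation}
If $R\geq R_0$, then $H\psi=z\psi$ for some $z$ and $\psi$ with $\abs{z-\lambda_1R^{-2}}\leq CR^{-3}$, $\norm{\psi}\leq2$ and
\begin{equation}
\sup_{\abs{x}\leq R/2}\abs{\psi-\psi_R}\leq CR^{-d/2-1},\qquad
\norm{\psi\1_{\{\abs{x}>s\}}}\leq C\ee^{-s/R}\quad(s>0).
\label{eq:psi}
\end{equation}
Here $R_0$ and $C$ depend only on $K$ and $d$.
\end{lemma}

\begin{proof}
\emph{Step 1: comparison with the Dirichlet problem.}
The symmetric bilinear form $\fh(v,v')=\int(\nabla v\cdot\nabla v'-\ii Wvv')$ satisfies
\[
\abs{\fh(v,\overline v)}\geq\calE(v)/\sqrt2,\qquad\abs{\fh(v,v')}^2\leq\calE(v)\calE(v').
\]
By \eqref{eq:coerc} and the inequality $\int_B\abs{v}^2\leq CR^2\int_B\abs{\nabla v}^2+CR\int_{\partial B}\abs{v}^2$, we have $\norm{v}^2\leq CR^2\calE(v)$. So $H$ is invertible by the Lax--Milgram lemma.

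Let $J$ be the inverse of the Dirichlet operator $-\Delta$ on $B$, extended by zero to $L^2(\bbR^d)$. Elliptic regularity and scaling give $\norm{\partial_nJf}_{L^2(\partial B)}\leq CR^{1/2}\norm{f}$. Put $w_f=H^{-1}f-Jf$. By Green's formula,
\begin{equation}
\fh(w_f,v)=\int_{B^c}fv-\int_{\partial B}(\partial_nJf)\,v,\quad v\in\sH^1 .
\label{eq:green}
\end{equation}
Taking $v=\overline{w_f}$ and using \eqref{eq:coerc}, we find $\calE(w_f)\leq CR\norm{f}^2$. Next we use the Aubin--Nitsche duality argument. For $g\in L^2$, formula \eqref{eq:green} gives $\fh(w_f,Jg)=0$, and so
\[
\Bigl\lvert\int w_fg\Bigr\rvert=\abs{\fh(w_f,H^{-1}g)}=\abs{\fh(w_f,w_g)}\leq CR\norm{f}\norm{g}.
\]
Thus $\norm{R^{-2}H^{-1}-R^{-2}J}\leq C/R$.

\emph{Step 2: the eigenvalue.}
The operator $R^{-2}J$ is self-adjoint, and its spectrum does not depend on $R$. The number $1/\lambda_1$ is a simple isolated eigenvalue with the eigenvector $\psi_R$. Comparing Riesz projections, we see that for large $R$ the operator $R^{-2}H^{-1}$ has an eigenvalue $1/\lambda_1+O(R^{-1})$, with an eigenvector $\psi$ satisfying $\norm{\psi-\psi_R}\leq C/R$. This gives the required $z$. In $B$ we have
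\[
(-\Delta-z)(\psi-\psi_R)=(z-\lambda_1R^{-2})\psi_R .
\]
After rescaling to the unit ball, interior elliptic estimates give the first bound in \eqref{eq:psi}.

\emph{Step 3: an Agmon-type estimate.}
Let $\chi$ be a bounded real Lipschitz function vanishing on $B$. From $\fh(\psi,\chi^2\overline\psi)=z\norm{\chi\psi}^2$ we get
\[
\fh(\chi\psi,\chi\overline\psi)=z\norm{\chi\psi}^2+\norm{\psi\nabla\chi}^2-2\ii\Im\int\overline\psi\,\nabla\chi\cdot\nabla(\chi\psi).
\]
Hence $\calE(\chi\psi)\leq CR^{-2}\norm{\chi\psi}^2+C\norm{\psi\nabla\chi}^2$. By \eqref{eq:coerc}, $\norm{\chi\psi}^2\leq KR\,\calE(\chi\psi)$. So for large $R$,
\[
\norm{\chi\psi}^2\leq CR\norm{\psi\nabla\chi}^2 .
\]
Take $\chi=\min\{1,(\abs{x}-s)_+/R\}$ with $s\geq R$. Then $m(s)=\int_{\abs{x}>s}\abs{\psi}^2$ satisfies $m(s+R)\leq CR^{-1}m(s)\leq\ee^{-2}m(s)$. Iteration gives the second bound in \eqref{eq:psi}.
\end{proof}

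\subsection{Optimality in Theorem~\ref{thm:FK}}\label{sec:opt}
Suppose that $W\geq\Gamma^{-1}$ on the shell $R+b+1<\abs{x}<2R$, where $R$ is large. Integrating the radial derivative over $R<\abs{x}<R+b+2$, we obtain
\begin{equation}
\int_{\partial B}\abs{v}^2+\int_{R<\abs{x}<2R}\abs{v}^2\leq C\calE(v).
\label{eq:shell}
\end{equation}
In particular, \eqref{eq:coerc} holds for any $W$ admissible for $X=\{\abs{x}\geq R+b\}$. In this case one can take $V=\abs{B(0,R+b)}$ in Theorem~\ref{thm:FK}, and Lemma~\ref{lma:mode} gives $\norm{\ee^{-\ii tH}}\geq\ee^{t\Im z}\geq\exp(-CtV^{-3/d})$.\qed

\subsection{Proof of the lower bound in Theorem~\ref{thm:main}}
Put $R=t^{1/(d+3)}$, $N=R^{d+2}$ and $\ell=R^{1/(d+2)}$. Consider the following conditions:
\begin{enumerate}[(a)]
\item $X$ has no points with $\abs{x}\leq R+b$;
\item $X$ meets every cell contained in $\{R+b<\abs{x}<3R\}$;
\item $X$ meets every cube of the grid $\ell\bbZ^d$ that intersects $\{2R\leq\abs{x}\leq N\}$.
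\end{enumerate}
Write the restriction of $X$ to $\{\abs{x}>R+b\}$ as the union of two independent Poisson processes of intensity $\nu/2$. The first of them satisfies (b) with probability at least $\ee^{-CR^d}$. The second fails to satisfy (c) with probability at most $CN^d\ee^{-\nu\ell^d/2}$, which tends to zero. Both are independent of (a). Hence (a)--(c) hold together with probability at least $\ee^{-CR^d}$.

On this event, $W_N$ satisfies the hypotheses of Lemma~\ref{lma:mode} with $K$ independent of $R$. Indeed, $W_N=0$ on $B$ by (a), and \eqref{eq:shell} holds by (b). Each cube $U$ in (c) contains a set of measure at least $c$ on which $W\geq\Gamma^{-1}$. The Poincar\'e inequality then gives
\[
\int_U\abs{v}^2\leq C\ell^{d+2}\int_U\bigl(\abs{\nabla v}^2+W\abs{v}^2\bigr),\qquad\ell^{d+2}=R .
\]
Finally, $W_N\geq1$ for $\abs{x}\geq N$. Adding these bounds yields \eqref{eq:coerc}.

Let $z$ and $\psi$ be the resulting eigenvalue and eigenfunction of $H_N$; then $-CR^{-3}\leq\Im z\leq0$. Set $u(s)=\ee^{-\ii sH}\phi$ and $I(s)=\int\psi\,u(s)$, with no complex conjugation. By \eqref{eq:psi} and the rapid decay of $\phi$,
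\[
I(0)=R^{-d/2}\Bigl(\psi_1(0)\int\phi+o(1)\Bigr),
\]
uniformly on our event. Thus $\abs{I(0)}\geq cR^{-d/2}$. Since $\int\psi\,Hu=\int(H\psi)u$, we have
\[
\abs{I'(s)+\ii zI(s)}\leq\norm{(W_N-W)\psi}\leq C\ee^{-R^{d+1}}
\]
by \eqref{eq:psi}. It follows that
\[
2\norm{u(t)}\geq\abs{I(t)}\geq cR^{-d/2}\ee^{-Ct/R^3}-Ct\,\ee^{-R^{d+1}}.
\]
As $t=R^{d+3}$, the right-hand side is at least $\ee^{-CR^d}$ for large $t$. Taking the probability of (a)--(c) into account, we obtain $\Pi(t)\geq\ee^{-CR^d}$. This finishes the proof of Theorem~\ref{thm:main}.\qed

\appendix

\section{Inequalities quoted from the literature}\label{sec:app}

\subsection{Compensated integrability}
For a matrix-valued function $T$ we write $(\Div T)_j=\sum_l\partial_lT_{jl}$.

\begin{proposition}[Serre]\label{prp:Serre}
Let $T$ be a smooth integrable function on $\bbR^d$ with values in real positive semi-definite symmetric $d\times d$ matrices. If $\norm{(\Div T)_j}_1\leq D_j$ with $D_j>0$, then
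\[
\norm{(\det T)^{1/d}}_{d/(d-1)}\leq C_d(D_1\cdots D_d)^{1/d}.
\]
\end{proposition}

For $d=1$ this is the inequality $\norm{T}_\infty\leq\norm{T'}_1$. For $d\geq2$ and compactly supported $T$, the left-hand side is at most $C_d\norm{\Div T}_1$ by \cite[Theorem~2.3]{Se}. Multiplying by cut-off functions on expanding balls extends this to integrable $T$. To get the product form, apply the result to $AT(A^{-1}x)A$, where $A$ is the diagonal matrix with entries $(D_1\cdots D_d)^{1/d}/D_j$. Here $\det A=1$, and the new divergence is $A(\Div T)(A^{-1}x)$.

\subsection{The uniform resolvent estimate}

\begin{proposition}[Kenig--Ruiz--Sogge]\label{prp:KRS}
Let $q=2(d+1)/(d+3)$ and $1/q+1/q'=1$. For all complex $z\notin[0,\infty)$,
\[
\norm{(-\Delta-z)^{-1}}_{L^q\to L^{q'}}\leq C_d\abs{z}^{-1/(d+1)}.
\]
\end{proposition}

See \cite{KRS}, and \cite{Fr} for a statement that includes $d=2$. For $d=1$ it follows from the explicit kernel of the resolvent.

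\subsection{Two probabilistic inequalities}

\begin{proposition}[Matrix Bernstein inequality, {\cite[Theorem~1.4]{Tr}}]\label{prp:Bern}
Let $Y_k$ be finitely many independent centred Hermitian $n\times n$ random matrices with $\norm{Y_k}\leq\beta$ and $\norm{\sum_k\bbE Y_k^2}\leq\sigma^2$. Then for $s>0$,
\[
\bbP\Bigl(\lambda_{\max}\Bigl(\sum_kY_k\Bigr)\geq s\Bigr)\leq n\exp\Bigl(-\frac{s^2/2}{\sigma^2+\beta s/3}\Bigr).
\]
\end{proposition}

\begin{proposition}[Talagrand, {\cite[Section~4.1]{Ta}}]\label{prp:Tal}
Let $\bbP$ be a product measure on $\{0,1\}^n$. For a non-empty set $\mathcal A\subset\{0,1\}^n$, define the convex distance
\[
d_T(\omega,\mathcal A)=\sup_{\alpha_k\geq0,\ \sum\alpha_k^2\leq1}\ \min_{\omega'\in\mathcal A}\ \sum_{k:\,\omega_k\neq\omega_k'}\alpha_k .
\]
Then $\bbP(\mathcal A)\,\bbP(d_T(\omega,\mathcal A)\geq s)\leq\ee^{-s^2/4}$ for $s>0$.
\end{proposition}

\end{document}
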